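\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Ff}{\mathbb F}
\newcommand{\Ll}{\mathbb L}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Oo}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\GK}{\mathscr G_K}
\newcommand{\sol}{\otimes^{\blacksquare}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ett}{\mathrm{\acute et}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
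\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Ordinary $p$-adic Hodge theory]{Ordinary $p$-adic Hodge theory for non-proper rigid-analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact correspondence on a quasi-compact rigid-analytic variety over $\mathbb C_p$ has a power of finite rank on mod $p$ \'etale cohomology, and that this power almost kills the defect of the primitive comparison map. The variety need not be proper, smooth or Stein. We deduce that the ordinary parts of its $p$-adic \'etale, Hyodo--Kato, de Rham and Hodge cohomology are finite-dimensional, and that they satisfy Fontaine's semistable conjecture and Hodge--de Rham degeneration. For the identity of a proper variety these are the theorems of Scholze, Colmez--Nizio\l{} and Bosco. As applications, we obtain comparison theorems for the \'etale cohomology of basins of attraction, and a tubular neighbourhood theorem with $p$-torsion coefficients.
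\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{\textbf{Introduction}}

Let $p$ be a prime, and let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ whose residue field is perfect. We write $C$ for the completion of an algebraic closure $\overline K$, $\GK$ for the Galois group of $\overline K/K$, and $\breve F\subset C$ for the fraction field of the Witt vectors of the residue field of $C$.

\subsection{Background and motivation}

The $p$-adic Hodge theory of a proper rigid-analytic variety $X$ over $C$ rests on two theorems of Scholze, \cite{Sch13}, \cite{SchSurvey}. The groups $H^i_{\ett}(X,\Ff_p)$ are finite, and the \emph{primitive comparison map}
\[
H^i_{\ett}(X,\Ff_p)\otimes\Oo_C/p\longrightarrow H^i_{\ett}(X,\Oo^+/p)
\]
is an almost isomorphism. They lead to the de Rham and semistable conjectures for proper varieties, \cite{Sch13}, \cite{CN}, \cite[Theorem 7.4]{Bos23}. Both theorems fail for the closed unit disc.

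Without properness there is still a comparison of \emph{complexes}. Extending results of Colmez--Nizio\l{}, Bosco expressed the $p$-adic pro-\'etale cohomology of any quasi-compact variety over $K$ as a homotopy fibre product of Hyodo--Kato and de Rham complexes, \cite[Theorem 7.1]{Bos23}. Colmez--Nizio\l{} conjectured a corresponding statement for the individual cohomology groups of smooth overconvergent varieties, and proved it for proper and for Stein varieties, among others (\cite{CN}, \cite[\S4]{CNsurvey}). In general their conjecture is false: Colmez--Nizio\l{}--Shao recently showed that it fails for a family of elliptic curves over a disc, \cite{CNS}.

One is therefore led to ask which part of the cohomology of a non-proper variety behaves like that of a proper one. Hida's theory \cite{Hida}, together with Ohta's Eichler--Shimura isomorphism \cite{Ohta}, suggests looking at the part on which a compact operator, such as $U_p$, acts by units. Katz's congruence formula \cite{Katz}, where the operator is Frobenius, suggests the same. Those results use the special geometry at hand. Our goal is to show that compactness alone suffices.

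\subsection{Compact correspondences}

A \emph{pair} $(X,X')$ consists of a quasi-compact separated rigid-analytic variety $X$ and a quasi-compact open subset $X'\subset X$, possibly empty. The reader may take $X'=\emptyset$ throughout.

\begin{df}\label{dfcompact}
A morphism $b:Y\to X$ of quasi-compact separated rigid-analytic varieties is \emph{compact} if the specialization of $b(Y)$ has proper closure in the special fibre of a formal model of $X$.

A \emph{compact correspondence} from a pair $(X_0,X_0')$ to a pair $(X_1,X_1')$ is a diagram
\[
X_0\xleftarrow{\ b\ }Y\xrightarrow{\ a\ }W\subset X_1
\]
with the following properties:
\begin{enumerate}[(i)]
\item $W$ is a quasi-compact open subset with $W\cup X_1'=X_1$, and $a$ is finite \'etale;
\item $b$ is compact, and restricts to a compact morphism $Y':=a^{-1}(W\cap X_1')\to X_0'$.
\end{enumerate}
When local systems $\Ll_0$ on $X_0$ and $\Ll_1$ on $X_1$ are given, a map $b^*\Ll_0\to a^*\Ll_1$ is part of the datum. For constant coefficients it is the identity.
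\end{df}

Such a correspondence induces a map $T=\mathrm{tr}_a\circ b^*$ on relative cohomology (\S\ref{action}). When the two pairs agree, we speak of a compact correspondence $T$ \emph{on} $(X,X')$. The shape of the definition is that of Conley's index pairs \cite{Conley}, and of the support conditions in higher Coleman theory \cite{BP}.

\begin{example}\
\begin{enumerate}[(i)]
\item The identity of a proper variety is compact.
\item Let $Z\subset\mathbb P^N_{\Ff_p}$ be a closed subscheme, cut out by the reductions of forms $g_j$ over $\Zz_p$. Let $X=\{|g_j|\le\rho\}$ be its tube of radius $\rho\in p^{\Qq}$, where $|p|<\rho<1$. The map $(x_i)\mapsto(x_i^p)$ is a compact endomorphism of $X$, since it lands in the tube of radius $\max(\rho^p,|p|)$. Here $Z$ need not lift to characteristic $0$.
\item The operator $U_p$ is a compact correspondence on a small strict neighbourhood of the ordinary locus of a compact Shimura curve.
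\item Let $r<|c|<1$, $X=\{|z|\le1\}$, $X'=\{r\le|z|\le1\}$ and $Y=W=\{|z|\le r\}$. Then $b(z)=z/c$ defines a compact correspondence on $(X,X')$. Thus pairs allow expanding directions as well as contracting ones.
\end{enumerate}
\end{example}

\subsection{Finite rank theorem}

We write $\mm$ for the maximal ideal of $\Oo_C$. The first main result concerns torsion coefficients.

\begin{theorem}[\S\ref{stationary}]\label{mainA}
Let $(X,X')$ be a pair over $C$, let $\Ll$ be an $\Ff_p$-local system on $X$, and let $T$ be a compact correspondence on $(X,X',\Ll)$. There is an integer $m\ge1$ such that, for all $i$:
\begin{enumerate}[(i)]
\item the endomorphism $T^m$ of $H^i_{\ett}(X,X';\Ll)$ has finite image;
\item the kernel and the cokernel of
\[
H^i_{\ett}(X,X';\Ll)\otimes_{\Ff_p}\Oo_C/p\longrightarrow H^i_{\ett}(X,X';\Ll\otimes\Oo^+/p)
\]
are killed by $\mm T^m$.
\end{enumerate}
\end{theorem}

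The operator $T$ itself may have infinite rank, already on the disc (Example \ref{disc}). Theorem \ref{mainA} is a special case of a result on sequences of compact correspondences, Theorem \ref{sequence}.

\begin{rem}[On the proof]
After inverting $T$, we follow Scholze's proof in the proper case, \cite[\S5]{Sch13}, with Zavyalov's almost coherence theorem \cite{Zav} as the local input. This gives an error term on which, for each $\varepsilon>0$, some power of $T$ is killed by $p^\varepsilon$. The power depends on $\varepsilon$, so this does not yet bound the rank of any $T^m$. The main new step is Lemma \ref{telescope}. It uses Frobenius to transport one such estimate to all scales, and then combines the scales to remove $\varepsilon$.
\end{rem}

\subsection{Semistable conjecture}

Let $S\subset\Zz_p[T]$ be the set of monic polynomials whose constant term is a unit. An \emph{ordinary decomposition} of a $\Zz_p[T]$-module $H$ is a decomposition
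\[
H=H^{\ord}\oplus H'
\]
such that some element of $S$ kills $H^{\ord}$ and every element of $S$ is bijective on $H'$. It is unique if it exists.

We use the Hyodo--Kato and de Rham cohomology of \cite[\S\S2--3]{Bos23}, and the period ring $B_{\log}=B[\log[p^\flat]]$ of Fargues--Fontaine. We write $\Omega^j$ for Guo's \'eh-differentials \cite{Guo}; for smooth varieties their cohomology is the usual Hodge cohomology.

\begin{theorem}[\S\ref{comparison}]\label{mainB}
Let $T$ be a compact correspondence on a pair $(X,X')$, all defined over $K$. Let $i\ge0$. The groups
\[
H^i_{\ett}(X_C,X'_C;\Qq_p),\quad H^i_{\HK}(X_C,X'_C),\quad H^i_{\dR}(X,X'),\quad H^{i-j}(X,X';\Omega^j)
\]
have ordinary decompositions. Their ordinary parts $V^i$, $D^i$, $D^i_{\dR}$, $H^{j,i-j}$ are finite-dimensional over $\Qq_p$, $\breve F$, $K$, $K$ respectively, and the following holds.
\begin{enumerate}[(i)]
\item All differentials of the Hodge--de Rham spectral sequence of $(X,X')$ vanish on the ordinary part, and there is a $\GK$-equivariant isomorphism
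\[
V^i\otimes_{\Qq_p}C\cong\bigoplus_j H^{j,i-j}\otimes_K C(-j).
\]
\item There is a $\GK$-equivariant filtered isomorphism
\[
V^i\otimes_{\Qq_p}B_{\dR}\cong D^i_{\dR}\otimes_K B_{\dR}.
\]
\item There is an isomorphism, compatible with $\GK$, $\varphi$ and $N$ and inducing the one in (ii),
\[
V^i\otimes_{\Qq_p}B_{\log}[1/t]\cong D^i\otimes_{\breve F}B_{\log}[1/t].
\]
Moreover, the following sequence is exact:
\begin{equation}\label{fundamental}
0\to V^i\to(D^i\otimes_{\breve F}B_{\log}[1/t])^{N=0,\varphi=1}\to(D^i_{\dR}\otimes_KB_{\dR})/\Fil^0\to0.
\end{equation}
\end{enumerate}
\end{theorem}

For $X$ proper, $X'=\emptyset$ and $T$ the identity, this is the semistable conjecture for proper varieties over $K$, \cite[Theorem 7.4]{Bos23}. In general the ambient groups are infinite-dimensional, and the full Hodge--de Rham spectral sequence does not degenerate.

\subsection{Consequences and limits}

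Theorem \ref{mainB} restricts the spectrum of $T$ on coherent cohomology. For instance, its unit eigenvalues are algebraic over $\Qq_p$, however large $K$ is. On a smooth affinoid, a non-zero ordinary differential form is closed and not exact (\S\ref{spectra}).

For some partially proper varieties the ordinary part accounts for all of the \'etale cohomology.

\begin{theorem}[\S\ref{basins}]\label{mainC}
Let $Z$ be a separated rigid-analytic variety over $K$ with an automorphism $g$. Suppose that $g$ restricts to a compact endomorphism of a quasi-compact open subset $X$, and that $Z=\bigcup_{n\ge0}g^{-n}(X)$. Then
\[
H^i_{\ett}(Z_C,\Zz_p)\cong H^i_{\ett}(X_C,\Zz_p)^{\ord}.
\]
In particular, this group is finitely generated, and $H^i_{\ett}(Z_C,\Zz_p)[1/p]$ is the de Rham representation $V^i$ of Theorem \ref{mainB}.
\end{theorem}

The last application involves no operator. It is a $p$-torsion counterpart of Huber's theorem on tubular neighbourhoods, \cite{Huber}.

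\begin{theorem}[\S\ref{tubes}]\label{mainD}
Let $U$ be a quasi-compact separated rigid-analytic variety over $C$, let $Z\subset U$ be a Zariski closed subvariety which is proper over $C$, and let $\Ll$ be an $\Ff_p$-local system on $U$. There is a quasi-compact open neighbourhood $U'$ of $Z$ such that, for all $i$, the maps
\[
H^i_{\ett}(U,\Ll)\to H^i_{\ett}(U',\Ll),\qquad H^i_{\ett}(U,\Ll)\to H^i_{\ett}(Z,\Ll)
\]
have the same kernel. In particular, the first map has finite image.
\end{theorem}

\begin{rem}[Limits]
Theorem \ref{mainB} is not a replacement for the Colmez--Nizio\l{} conjecture on the whole cohomology. It requires a compact correspondence, and it describes only the part of slope $0$. The second restriction is necessary: finiteness and degeneration both fail in arbitrarily small positive slope (Example \ref{disc}).
\end{rem}

\subsection{Leitfaden of the paper}

Section \ref{prelim} constructs the operator $T$ and the functor of ordinary parts, and shows that $T$ is compact on $\Oo^+/p$-cohomology. Theorem \ref{mainA} and its $\Zz_p$-adic form are proved in \S\ref{finiterank}. In \S\ref{comparison} we combine them with Bosco's comparison of complexes to prove Theorem \ref{mainB}. The applications are in \S\ref{applications}.

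\subsection{Notation and conventions}

\begin{description}
\item[Cohomology] Rigid-analytic varieties are adic spaces. For a cohomology theory $F$ we set $F(X,X'):=\fib(F(X)\to F(X'))$. Unadorned $R\Gamma$ is pro-\'etale cohomology, as in \cite{Bos23}. On quasi-compact separated varieties it computes \'etale cohomology with coefficients in $\Ff_p$, $\Zz_p$, $\Qq_p$ and $\Oo^+/p$. Tensor products, quotients and completions of complexes are derived.

\item[Almost mathematics] We put $\Oo^\flat:=\Oo_{C^\flat}$, with maximal ideal $\mm^\flat$, and $\varpi:=p^\flat$. We identify $\Oo^\flat/\varpi=\Oo_C/p$ and $\widehat\Oo^{\flat+}/\varpi=\Oo^+/p$. Almost notions refer to the maximal ideals. Almost finitely generated modules are stable under submodules, quotients and extensions, \cite[\S2]{Sch13}.

\item[Solid modules] We write $\sol$ for the solid tensor product. From Corollary \ref{integral} on, cohomology complexes are regarded as solid complexes, as in \cite{Bos23}. Those with coefficients in a $\Zz_p$-local system $\Ll$, or in $\Ll\otimes\widehat\Oo^+$, are $p$-complete and discrete modulo $p$.
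\end{description}

\section{\textbf{Preliminaries}}\label{prelim}

\subsection{Action on cohomology}\label{action}

Keep the notation of Definition \ref{dfcompact}, and put $W':=W\cap X_1'$. For an \'etale sheaf of complexes $F$ on quasi-compact separated varieties, we define $T$ as the composite
\[
F(X_0,X_0')\xrightarrow{\ b^*\ }F(Y,Y')\xrightarrow{\ \mathrm{tr}_a\ }F(W,W')\simeq F(X_1,X_1').
\]
The isomorphism is Mayer--Vietoris for the covering $X_1=W\cup X_1'$. The trace comes from the map of \'etale sheaves $\Zz[W]\to\Zz[Y]$ which sends a point to the sum of its preimages. Hence $T$ commutes with every morphism of sheaves $F\to G$.

Suppose that $F$ is $\Qq$-linear. If $W''\to W$ is a finite Galois covering splitting $Y$, then $F(W)$ is the direct summand of invariants in $F(W'')$, and over $W''$ the trace is a finite sum. It follows that the operator on $F\sol A$ is $T\otimes1$, for any solid module $A$.

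With coefficients, we use the given map $b^*\Ll_0\to a^*\Ll_1$ and the trace $a_*a^*\to\mathrm{id}$. This defines
\[
T:R\Gamma(X_0,X_0';\Ll_0\otimes\mathcal F)\to R\Gamma(X_1,X_1';\Ll_1\otimes\mathcal F),
\]
naturally in the period sheaf $\mathcal F$. In particular, for $\mathcal F=\widehat\Oo^{\flat+}$ it is $\Oo^\flat$-linear and commutes with Frobenius.

\subsection{Ordinary parts}

\begin{df}
For a complex $M$ of (solid) $\Zz_p$-modules with an endomorphism $T$, we set
\[
M^{\ord}:=\fib(M\to S^{-1}M).
\]
\end{df}

The localization is a filtered colimit. Thus $(-)^{\ord}$ is an exact functor, and it commutes with tensoring by a (solid) module.

\begin{lemma}\label{decomposition}
Suppose that each $H^i(M^{\ord})$ is killed by an element of $S$. Then each $H^i(M)$ has an ordinary decomposition, with ordinary part $H^i(M^{\ord})$.
\end{lemma}

\begin{proof}
The boundary maps $S^{-1}H^{i-1}(M)\to H^i(M^{\ord})$ vanish, since some $Q\in S$ is bijective on the source and zero on the target. So we have exact sequences
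\[
0\to H^i(M^{\ord})\to H^i(M)\to S^{-1}H^i(M)\to0.
\]
If $Q\in S$ kills the first term, then $Q\cdot H^i(M)$ maps isomorphically onto the third.
\end{proof}

\subsection{Compactness modulo $p$}

The condition defining a compact morphism holds for all formal models if it holds for one. Indeed, any two models are dominated by a third through proper morphisms, and the special fibres are separated.

We use the following results of Zavyalov, \cite[\S\S3--6]{Zav}. Let $\mathfrak X$ be a formal model of a $d$-dimensional variety $X$ over $C$, and let $\Ll$ be an $\Ff_p$-local system on $X$.
\begin{enumerate}[(a)]
\item The complex of nearby cycles $R\nu_*(\Ll\otimes\Oo^+/p)$ on the scheme $\mathfrak X/p$ has quasi-coherent, almost coherent cohomology sheaves, which are almost zero in degrees $>d$.
\item On schemes of finite presentation over $\Oo_C/p$, bounded above almost coherent complexes are stable under derived pullback and under proper pushforward.
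\end{enumerate}

\begin{prop}\label{compact}
For a compact correspondence over $C$ with $\Ff_p$-local systems as coefficients, the map
\[
T:H^i(X_0,X_0';\Ll_0\otimes\Oo^+/p)\to H^i(X_1,X_1';\Ll_1\otimes\Oo^+/p)
\]
has almost finitely generated image. Its source is almost zero unless $0\le i\le2\dim X_0+1$.
\end{prop}

\begin{proof}
The second assertion follows from (a). For the first, it suffices to treat $b^*$. Choose a formal model $\beta:\mathfrak Y\to\mathfrak X$ of $b$ in which $Y'$ and $X_0'$ are the generic fibres of open subsets $\mathfrak Y'$ and $\mathfrak X'$.

The map $\mathfrak Y'/p\to\mathfrak X'/p$ factors through a finitely presented closed subscheme $Z'$ which is proper over $\Oo_C/p$. To see this, take a finitely generated ideal whose zero set is the closure of the image. Its pullback is nilpotent, so a power of it defines such a $Z'$. As $Z'$ is proper, it is also closed in $\mathfrak X/p$. In the same way we find a proper, finitely presented closed subscheme $Z\subset\mathfrak X/p$ through which both $\mathfrak Y/p$ and $Z'$ factor.

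Put $\mathcal G:=R\nu_*(\Ll_0\otimes\Oo^+/p)$, regarded as a bounded complex of almost modules. The map $b^*$ is induced by the base change map $L\beta^*\mathcal G\to R\nu_*(b^*\Ll_0\otimes\Oo^+/p)$. It therefore factors through
\[
\fib\big(R\Gamma(Z,\mathcal G\otimes\Oo_Z)\to R\Gamma(Z',\mathcal G\otimes\Oo_{Z'})\big).
\]
By (a) and (b), this complex has almost finitely generated cohomology.
\end{proof}

\section{\textbf{Finite rank theorem}}\label{finiterank}

In this section all varieties are defined over $C$. We prove the result for sequences first, and then specialize to a single operator.

\subsection{Frobenius complexes}

\begin{df}
A \emph{$\varphi$-complex} is a complex $M$ of $\Oo^\flat$-modules with a Frobenius-semilinear automorphism $\varphi$. We set
\[
\Sol(M):=\fib\big(\varphi-1:M\otimes_{\Oo^\flat}C^\flat/\mm^\flat\to M\otimes_{\Oo^\flat}C^\flat/\mm^\flat\big).
\]
\end{df}

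Since $M\otimes C^\flat/\mm^\flat=\cone(\mm^\flat\otimes M\to M[1/\varpi])$, the functor $\Sol$ is exact and commutes with colimits. It kills almost zero complexes, and complexes on which $\varpi$ is invertible. In particular, it is insensitive to $\varpi$-adic completion.

The map $\varphi-1$ is bijective on $\mm^\flat$, and surjective on $C^\flat$ with kernel $\Ff_p$. So $\Sol(P\otimes\Oo^\flat)=P$ for any complex $P$ of $\Ff_p$-vector spaces. The same two facts hold for the pro-\'etale sheaves $\mm^\flat\widehat\Oo^{\flat+}$ and $\widehat\Oo^\flat$, and the cohomology of a pair commutes with filtered colimits. Hence, for an $\Ff_p$-local system $\Ll$, the natural map
\begin{equation}\label{AS}
R\Gamma(X,X';\Ll)\otimes\Oo^\flat\to R\Gamma(X,X';\Ll\otimes\widehat\Oo^{\flat+})
\end{equation}
becomes an isomorphism after applying $\Sol$. Its target is a $\varpi$-complete $\varphi$-complex.

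We recall the lemma on which the proper case is based.

\begin{lemma}[{Scholze, \cite[Lemma 2.12]{Sch13}}]\label{scholze}
Let $M$ be a $\varpi$-complete $\varphi$-complex such that each $H^i(M/\varpi)$ is almost finitely generated. Then each $H^i(M)$ is almost isomorphic to a finite free $\Oo^\flat$-module, in such a way that $\varphi$ becomes the coordinatewise Frobenius.
\end{lemma}

\begin{proof}
Apply \emph{loc.\ cit.}\ to the modules $H^i(M/\varpi^k)$, $k\ge1$, with the maps induced by reduction, by $\varpi$ and by $\varphi$. It gives almost isomorphisms $H^i(M/\varpi^k)\cong(\Oo^\flat/\varpi^k)^{r_i}$ compatible with these maps. The $R^1\varprojlim$ of these systems is almost zero, so we may pass to the limit.
\end{proof}

\subsection{Sequences of correspondences}

Consider pairs $(X_n,X_n')$, $n\ge0$, of bounded dimension, with $\Ff_p$-local systems $\Ll_n$ and a compact correspondence from each pair to the next. We obtain direct systems
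\[
R_n:=R\Gamma(X_n,X_n';\Ll_n),\qquad M_n:=R\Gamma(X_n,X_n';\Ll_n\otimes\widehat\Oo^{\flat+}),
\]
\[
E_n:=\cone(R_n\otimes\Oo^\flat/\varpi\to M_n/\varpi).
\]
Call a direct system of complexes \emph{null} (resp.\ \emph{almost null}) if for every $n$ there is $m\ge n$ such that the transition map from $n$ to $m$ is zero (resp.\ almost zero) on all cohomology groups. Both properties are stable under cones and shifts.

\begin{theorem}\label{sequence}
Assume that $\colim_nH^i(M_n/\varpi)$ is almost finitely generated for all $i$. Then:
\begin{enumerate}[(i)]
\item the complex $P:=\colim_nR_n$ is perfect over $\Ff_p$;
\item for every $n$ there is $m\ge n$ such that $H^*(R_n)\to H^*(R_m)$ has finite image;
\item the system $(E_n)$ is almost null.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the colimit.} Let $M$ be the $\varpi$-adic completion of $\colim_nM_n$. By \eqref{AS}, the map $P\otimes\Oo^\flat\to M$ induces an isomorphism $P\simeq\Sol(M)$. By assumption, Lemma \ref{scholze} applies to $M$. So $H^i(M)$ is almost isomorphic to $(\Oo^\flat)^{r_i}$ with its standard Frobenius, and $r_i=0$ for all but finitely many $i$ by Proposition \ref{compact}. It follows that
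\[
H^i(M\otimes C^\flat/\mm^\flat)\cong(C^\flat/\mm^\flat)^{r_i},\qquad H^i(P)\cong\Ff_p^{r_i}.
\]
This proves (i).

The map $H^i(P)\otimes\Oo^\flat\to H^i(M)$ is, as an almost morphism, given by a matrix over $\Oo^\flat$. This matrix is fixed by Frobenius, so it has entries in $\Ff_p$. It is then also the matrix of the map induced on $\Sol$, so it is invertible. Thus $P\otimes\Oo^\flat\to M$ is an almost isomorphism.

\emph{Step 2: an estimate at one scale.} As $P$ is perfect, its identity lifts to a map $P\to R_{n_0}$ for some $n_0$. We may discard the terms with $n<n_0$. Define $\varpi$-complete $\varphi$-complexes
\[
N_n:=\cone(P\otimes\Oo^\flat\to M_n).
\]
By Step 1, $\colim_nH^i(N_n/\varpi)$ is almost zero. Also by Step 1, the maps $H^i(P)\otimes\Oo^\flat/\varpi\to H^i(M_n/\varpi)$ are almost injective, so the maps $H^i(M_n/\varpi)\to H^i(N_n/\varpi)$ are almost surjective. By Proposition \ref{compact}, the image $I$ of $H^i(N_n/\varpi)$ in $H^i(N_{n+1}/\varpi)$ is therefore almost finitely generated.

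Put $\varepsilon:=p^{-2}$, and write $\varpi^\varepsilon=c_1c_2$ with $c_1,c_2\in\mm^\flat$. The module $c_1I$ lies in a finitely generated submodule $I_0\subset I$. The module $c_2I_0$ maps to zero in the colimit, hence at some finite stage. Only finitely many $i$ contribute. So for every $n$ there is $n'\ge n$ such that
\begin{equation}\label{onescale}
\varpi^\varepsilon\ \text{kills the image of}\ H^*(N_n/\varpi)\to H^*(N_{n'}/\varpi).
\end{equation}

\emph{Step 3: conclusion.} Apply \eqref{onescale} twice and use Lemma \ref{telescope} below. This shows that $(N_n)$ is almost null. Hence $(N_n/\varpi)$ is almost null, while $(\mm^\flat\otimes N_n)$ and $(N_n[1/\varpi])$ are null. So the system
\[
\Sol(N_n)=\cone(P\to R_n)
\]
is null. For $m\gg n$, the image of $H^*(R_n)$ in $H^*(R_m)$ is therefore contained in the image of $H^*(P)$, which proves (ii). Finally, $E_n$ is the cone of $\cone(P\to R_n)\otimes\Oo^\flat/\varpi\to N_n/\varpi$, which proves (iii).
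\end{proof}

It remains to prove the lemma used in Step 3.

\begin{lemma}\label{telescope}
Let $N\xrightarrow{f}N'\xrightarrow{g}N''$ be morphisms of $\varphi$-complexes, with $N''$ being $\varpi$-complete. Let $\varepsilon=p^{-2}$. Suppose that $\varpi^\varepsilon f$ and $\varpi^\varepsilon g$ are zero on the cohomology of the reductions modulo $\varpi$. Then $gf:H^*(N)\to H^*(N'')$ is almost zero.
\end{lemma}

\begin{proof}
Throughout, $s$ runs over $p^{\Zz}$. Applying powers of $\varphi$, we see that $\varpi^{\varepsilon s}f$ and $\varpi^{\varepsilon s}g$ are zero on the cohomology of the reductions modulo $\varpi^s$. Fix $i$, and write $H,H',H''$ for the $i$-th cohomology of $N,N',N''$. For any complex $L$ we have exact sequences
\[
0\to H^j(L)/\varpi^s\to H^j(L/\varpi^s)\to H^{j+1}(L)[\varpi^s]\to0.
\]
They give, for all $s$,
\begin{equation}\label{twobounds}
\varpi^{\varepsilon s}f(H)\subset\varpi^sH',\qquad\varpi^{\varepsilon s}g(H'[\varpi^s])=0.
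\end{equation}

Let $x\in H$. By the first relation, for every $s$ we can write
\begin{equation}\label{split}
f(x)=\varpi^{(1-\varepsilon)s}u_s+v_s,\qquad u_s,v_s\in H',\quad\varpi^{\varepsilon s}v_s=0.
\end{equation}
Comparing two consecutive scales gives
\[
v_s-v_{s/p}=\varpi^{(1-\varepsilon)s/p}w_s,\qquad\text{where}\quad w_s:=u_{s/p}-\varpi^{(1-\varepsilon)(s-s/p)}u_s.
\]
The left-hand side is killed by $\varpi^{\varepsilon s}$, and $\varepsilon+(1-\varepsilon)/p\le1$. So $w_s\in H'[\varpi^s]$. The second relation of \eqref{twobounds} now gives
\begin{equation}\label{killw}
\varpi^{\varepsilon s}g(w_s)=0.
\end{equation}

Since $(1-\varepsilon)/p\ge\varepsilon$, we deduce that $g(v_s)=g(v_{s/p})$. Thus $v:=g(v_s)$ is independent of $s$. It is killed by $\varpi^{\varepsilon s}$ for all $s$, hence by $\mm^\flat$.

Put $\kappa:=1-\varepsilon-p\varepsilon>0$ and $z_s:=\varpi^{p\varepsilon s}g(u_s)$. Then \eqref{killw} and \eqref{split} read
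\[
z_{s/p}=\varpi^{\kappa(s-s/p)}z_s,\qquad\varpi^{\kappa s}z_s=gf(x)-v.
\]
Hence $\varpi^{-\kappa s}\mapsto z_s$ defines an $\Oo^\flat$-linear map $C^\flat\to H''$ which sends $1$ to $gf(x)-v$. The module $H''$ is derived $\varpi$-complete, so every such map vanishes. Therefore $gf(x)=v$, which is killed by $\mm^\flat$.
\end{proof}

\subsection{A single correspondence}\label{stationary}

\begin{proof}[Proof of Theorem \ref{mainA}]
Apply Theorem \ref{sequence} to the constant sequence $(X,X',\Ll)$ with transition maps $T$. Its hypothesis holds by Proposition \ref{compact} and Lemma \ref{length} below. Part (i) follows at once. For part (ii), note that the kernel of the comparison map is a quotient of $H^{i-1}(E_0)$, and its cokernel is a submodule of $H^i(E_0)$.
\end{proof}

\begin{lemma}\label{length}
Let $T$ be an endomorphism of an $\Oo_C/p$-module $H$ such that $T(H)$ is almost finitely generated. Then $H[T^{-1}]$ is almost finitely generated.
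\end{lemma}

\begin{proof}
We use the normalized length $\lambda$ of torsion $\Oo_C$-modules, \cite[\S2]{Fal}. It is additive, it is finite on submodules of finitely generated modules, and it vanishes only on almost zero modules.

Let $I$ be the image of $T(H)$ in $H[T^{-1}]$. It is almost finitely generated, and $T$ is an injective endomorphism of it. For $c\in\mm$ we have $\lambda(T(cI))=\lambda(cI)<\infty$, so $cI/T(cI)$ is almost zero. As $c$ is arbitrary, $I/TI$ is almost zero. Hence the inclusion $I\subset\bigcup_nT^{-n}I=H[T^{-1}]$ is an almost isomorphism.
\end{proof}

We now pass to $p$-adic coefficients.

\begin{cor}\label{integral}
Let $\Ll$ be a $\Zz_p$-local system on $X$, let $T$ be a compact correspondence on $(X,X',\Ll)$, and put $R:=R\Gamma(X,X';\Ll)$.
\begin{enumerate}[(i)]
\item We have $R\simeq R^{\ord}\oplus R'$, where $R^{\ord}$ is a perfect complex over $\Zz_p$ on which $T$ is invertible, and $T$ is nilpotent on $H^*(R'/p)$. The cohomology of $R^{\ord}$ is killed by some $Q_0\in S$.
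\item Every $Q\in\Oo_C[T]$ with $Q(0)\in\Oo_C^\times$ acts invertibly on
\[
\cone\big(R^{\ord}\otimes_{\Zz_p}C\to R\Gamma(X,X';\Ll\otimes\widehat\Oo)\big).
\]
In particular, $R^{\ord}\otimes_{\Zz_p}C\simeq R\Gamma(X,X';\Ll\otimes\widehat\Oo)^{\ord}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $P$ be the $p$-adic completion of $R[T^{-1}]$, and let $R':=\fib(R\to P)$. By Theorem \ref{mainA}(i), the complex $P/p$ is perfect and $T$ is nilpotent on $H^*(R'/p)$. So $P$ is perfect over $\Zz_p$.

As $T$ is an automorphism of $P$, some $T^n-1$ is divisible by $p$ on $H^*(P)$, in the sense that its image lies in $pH^*(P)$. By Cayley--Hamilton, $H^*(P)$ is killed by a monic polynomial $Q_0$ congruent to a power of $T^n-1$ modulo $p$, and then $Q_0\in S$. Every element of $S$ is invertible on $R'/p$, hence on the $p$-complete complex $R'$. It follows that $R^{\ord}\to R\to P$ is an isomorphism. This proves (i).

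For (ii), let $E$ be the cone of $R^{\ord}\otimes\Oo_C\to R\Gamma(X,X';\Ll\otimes\widehat\Oo^+)$. By (i) and Theorem \ref{mainA}(ii), the groups $H^*(E/p)$ are killed by $\mm T^m$ for some $m$. So $Q$ is an almost isomorphism on them. The cone $E_Q$ of $Q$ on $E$ is $p$-complete, and $E_Q/p^n$ is discrete and almost zero for every $n$. Hence $E_Q$ is almost zero, and $E_Q[1/p]=0$.
\end{proof}

\section{\textbf{Comparison with de Rham and Hyodo--Kato cohomology}}\label{comparison}

This section proves Theorem \ref{mainB}.

\subsection{The comparison of complexes}

We use the following results. The Hodge filtration on $R\Gamma_{\dR}(X)$ is finite, with graded pieces $R\Gamma(X,\Omega^j)[-j]$, \cite[\S2.2]{Bos23}.

\begin{theorem}[{Bosco, \cite[Theorems 5.2, 5.3, 7.1]{Bos23}}]\label{bosco}
Let $X$ be a quasi-compact separated rigid-analytic variety over $K$. There are natural isomorphisms
\begin{align}
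R\Gamma(X_C,\Bb_{\dR}^+)&\simeq\Fil^0(R\Gamma_{\dR}(X)\sol_KB_{\dR}),\label{BdR}\\
R\Gamma_{\HK}(X_C)\sol_{\breve F}B_{\dR}^+&\simeq R\Gamma_{\dR}(X)\sol_KB_{\dR}^+,\label{HK}
\end{align}
and a natural $\GK$-equivariant pullback square
\begin{equation}\label{square}
\begin{tikzcd}
R\Gamma(X_C,\Qq_p)\arrow[r]\arrow[d]&(R\Gamma_{\HK}(X_C)\sol_{\breve F}B_{\log}[1/t])^{N=0,\varphi=1}\arrow[d]\\
\Fil^0(R\Gamma_{\dR}(X)\sol_KB_{\dR})\arrow[r]&R\Gamma_{\dR}(X)\sol_KB_{\dR}
\end{tikzcd}
\end{equation}
whose vertical maps are induced by \eqref{BdR} and \eqref{HK}.
\end{theorem}

By naturality, Theorem \ref{bosco} holds for pairs. By \S\ref{action}, all its maps commute with $T$. When $T$ is defined over $K$, it also commutes with $\GK$, $\varphi$, $N$ and the Hodge filtration.

\subsection{Proof of Theorem \ref{mainB}}

Put
\[
V:=R\Gamma(X_C,X_C';\Qq_p)^{\ord},\quad D:=R\Gamma_{\HK}(X_C,X_C')^{\ord},\quad D_{\dR}:=R\Gamma_{\dR}(X,X')^{\ord}.
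\]
The last complex has a finite filtration, with $\gr^jD_{\dR}=R\Gamma(X,X';\Omega^j)^{\ord}[-j]$. By Corollary \ref{integral}, $V$ is perfect and its cohomology is killed by some $Q_0\in S$.

\emph{Step 1: finiteness.} Taking ordinary parts in \eqref{BdR} gives a $\GK$-equivariant map
\begin{equation}\label{period}
V\otimes_{\Qq_p}B_{\dR}^+\to\Fil^0(D_{\dR}\sol_KB_{\dR}).
\end{equation}
Since $\Bb_{\dR}^+/t=\widehat\Oo$, Corollary \ref{integral}(ii) says that \eqref{period} is an isomorphism modulo $t$:
\begin{equation}\label{HT}
V\otimes_{\Qq_p}C\simeq\bigoplus_j\gr^jD_{\dR}\sol_KC(-j).
\end{equation}
By Lemma \ref{descent} below, each $\gr^jD_{\dR}$ is perfect over $K$, and its cohomology is killed by $Q_0$. So $D_{\dR}$ is perfect, with cohomology killed by a power of $Q_0$.

Reducing \eqref{HK} modulo $t$ gives $D\sol_{\breve F}C\simeq D_{\dR}\otimes_KC$. By the same lemma, $D$ is perfect over $\breve F$, with cohomology killed by a power of $Q_0$. Lemma \ref{decomposition} now yields all the ordinary decompositions, with
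\[
V^i=H^i(V),\quad D^i=H^i(D),\quad D^i_{\dR}=H^i(D_{\dR}),\quad H^{j,i-j}=H^i(\gr^jD_{\dR}).
\]

\emph{Step 2: de Rham comparison.} Both sides of \eqref{period} are perfect complexes over $B_{\dR}^+$. By Nakayama's lemma, \eqref{period} is an isomorphism. Inverting $t$ in it, and using \eqref{HT}, we get
\[
\dim_KD^i_{\dR}=\dim_{\Qq_p}V^i=\sum_j\dim_KH^{j,i-j}.
\]
Hence the spectral sequence of the filtered complex $D_{\dR}$ degenerates. This is the ordinary part of the Hodge--de Rham spectral sequence, so together with \eqref{HT} we obtain (i). By the degeneration, \eqref{period} induces isomorphisms
\begin{equation}\label{lattice}
V^i\otimes_{\Qq_p}B_{\dR}^+\cong\Fil^0(D^i_{\dR}\otimes_KB_{\dR}),
\end{equation}
which proves (ii).

\emph{Step 3: semistable comparison.} As in the proper case (\cite{CN}, \cite[\S7.2]{Bos23}), we pass to the Fargues--Fontaine curve $\FF$. Each $D^i$ is a finite $(\varphi,N)$-module over $\breve F$. By \cite[Lemmas 7.5 and 7.6]{Bos23}, $N$ is surjective on $D^i\otimes B_{\log}[1/t]$. Moreover, its kernel is identified with $D^i\otimes B[1/t]$ by a $B_{\log}[1/t]$-linear automorphism, and $\varphi-1$ is surjective on this kernel. So the ordinary part of the upper right corner of \eqref{square} has $i$-th cohomology
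\[
M_e^i:=(D^i\otimes_{\breve F}B_{\log}[1/t])^{N=0,\varphi=1}.
\]
This is the module of sections, away from $\infty$, of the vector bundle attached to $D^i$, \cite[\S\S8, 10]{FF}. Thus it is finite free over $B_e=B[1/t]^{\varphi=1}$, and
\begin{equation}\label{Me}
M_e^i\otimes_{B_e}B_{\log}[1/t]\cong D^i\otimes_{\breve F}B_{\log}[1/t].
\end{equation}
By \eqref{HK} we get $M_e^i\otimes_{B_e}B_{\dR}\cong D^i_{\dR}\otimes_KB_{\dR}$. Gluing $M_e^i$ to the lattice $\Fil^0$ at $\infty$ defines a vector bundle $\mathcal E^i$ on $\FF$.

The ordinary part of \eqref{square} gives a long exact sequence
\[
\cdots\to V^i\to M_e^i\oplus\Fil^0(D^i_{\dR}\otimes B_{\dR})\to D^i_{\dR}\otimes B_{\dR}\to V^{i+1}\to\cdots.
\]
By \eqref{lattice}, the map out of $V^i$ is injective for every $i$. So the sequence breaks up into the short exact sequences \eqref{fundamental}. In other words,
\[
H^0(\FF,\mathcal E^i)=V^i,\qquad H^1(\FF,\mathcal E^i)=0.
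\]
By the classification of vector bundles on $\FF$, \cite[\S8]{FF}, the vanishing of $H^1$ excludes negative slopes, and the finite dimension of $H^0$ excludes positive slopes. Hence $\mathcal E^i\cong V^i\otimes\Oo_{\FF}$, and $M_e^i\cong V^i\otimes B_e$. Substituting in \eqref{Me} proves (iii). The compatibilities hold because the isomorphism is the linear extension of the top arrow of \eqref{square}. \qed

\medskip
Step 1 relied on the following fact.

\begin{lemma}\label{descent}
Let $L\in\{K,\breve F\}$. The functor $-\sol_LC$ on solid $L$-vector spaces is exact and faithful. If $H\sol_LC\cong C^n$, then $H\cong L^n$.
\end{lemma}

\begin{proof}
Exactness is \cite[Corollary A.65]{Bos21}. Since $L$ is discretely valued, it is a direct summand of the $L$-Banach space $C$. So $H$ is functorially a direct summand of $H\sol_LC$, which gives faithfulness. In the last assertion, it also shows that $H$ is a Banach space. Then $H\sol_LC$ is the completed tensor product, so $\dim_LH=n$.
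\end{proof}

\section{\textbf{Applications}}\label{applications}

\subsection{Spectra on coherent cohomology}\label{spectra}

\begin{cor}
In the setting of Theorem \ref{mainB}, we have
\[
\prod_j\det(1-xT\mid H^{j,i-j})=\det(1-xT\mid V^i)\in\Zz_p[x].
\]
Every eigenvalue $\alpha\in\overline K$ of $T$ on $H^{i-j}(X,X';\Omega^j)\otimes_K\overline K$ satisfies $|\alpha|\le1$. If $|\alpha|=1$, then $\alpha$ is an eigenvalue of $T$ on $V^i$, so it is algebraic over $\Qq_p$.
\end{cor}

\begin{proof}
The identity follows from Theorem \ref{mainB}(i), and $T$ is an automorphism of a lattice in $V^i$ by Corollary \ref{integral}(i). Suppose that $|\alpha|\ge1$. By Corollary \ref{integral}(ii), $1-\alpha^{-1}T$ is invertible on the non-ordinary part of $H^i(X_C,X_C';\widehat\Oo)$. By \eqref{BdR} modulo $t$, this cohomology group contains $H^{i-j}(X,X';\Omega^j)\otimes_K\overline K$, compatibly with $T$. So $\alpha$ is an eigenvalue on $V^i\otimes C$, and in particular $|\alpha|=1$.
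\end{proof}

\begin{cor}
Let $T$ be a compact correspondence on a smooth affinoid $X$ over $K$. Then $\Omega^i(X)^{\ord}$ consists of closed forms, and maps isomorphically onto $H^i_{\dR}(X)^{\ord}$. We have
\[
H^i_{\ett}(X_C,\Qq_p(i))^{\ord}\otimes_{\Qq_p}C\cong\Omega^i(X)^{\ord}\otimes_KC,
\]
and the inertia subgroup of $\GK$ acts on $H^i_{\ett}(X_C,\Qq_p(i))^{\ord}$ through a finite quotient.
\end{cor}

\begin{proof}
Higher coherent cohomology vanishes on $X$, so the first two sentences follow from Theorem \ref{mainB}(i), except for the claim on inertia. That claim is Sen's theorem on representations which become trivial over $C$, \cite{Sen}.
\end{proof}

\subsection{Basins of attraction}\label{basins}

\begin{proof}[Proof of Theorem \ref{mainC}]
Identify $g^{-n}(X)$ with $X$ by $g^n$. The inclusion $g^{-n}(X)\subset g^{-n-1}(X)$ then becomes $g:X\to X$. Writing $R=R\Gamma(X_C,\Zz_p)$ and $T=g^*$, we obtain
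\[
R\Gamma_{\ett}(Z_C,\Zz_p)\simeq R\varprojlim\big(\cdots\xrightarrow{T}R\xrightarrow{T}R\big).
\]
Decompose $R\simeq R^{\ord}\oplus R'$ as in Corollary \ref{integral}(i). The first summand contributes $R^{\ord}$, since $T$ is invertible on it. The contribution of the second is $p$-complete, and it vanishes modulo $p$ because $T$ is nilpotent on $H^*(R'/p)$. So it is zero.
\end{proof}

\subsection{Tubular neighbourhoods}\label{tubes}

\begin{proof}[Proof of Theorem \ref{mainD}]
Choose a formal model $\mathfrak U$ of $U$, and let $\mathcal I$ be the finitely generated ideal of the closure $\mathfrak Z$ of $Z$. Since $Z$ is proper, so is $\mathfrak Z$, \cite{Tem}. For $n\ge0$ put
\[
U_n:=\{x\in U:|\mathcal I(x)|\le|p|^n\}.
\]
A formal model of $U_n$ is obtained by adjoining the functions $f/p^n$, for $f$ a local section of $\mathcal I$. The subset $U_{n+1}$ specializes into the locus of its special fibre where all these functions vanish. This locus is a closed subscheme of the special fibre of $\mathfrak Z$. Hence $U_{n+1}\to U_n$ is compact.

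We have $Z^\diamondsuit=\varprojlim_nU_n^\diamondsuit$, and the \'etale sheaf $\Oo^+_U/p$ restricts to $\Oo_Z^+/p$, as one sees on stalks. By \cite[Proposition 14.9]{Sch17},
\[
\colim_nH^i(U_n,\Ll)=H^i(Z,\Ll),\qquad\colim_nH^i(U_n,\Ll\otimes\Oo^+/p)=H^i(Z,\Ll\otimes\Oo^+/p).
\]
The last group is almost finitely generated, by Proposition \ref{compact} applied to the identity of $Z$. So Theorem \ref{sequence} applies, and the image of $H^*(U,\Ll)$ in some $H^*(U_m,\Ll)$ is finite. The finitely many elements of this image which vanish on $Z$ all vanish on some $U_{m'}$. We take $U':=U_{m'}$.
\end{proof}

\subsection{Positive slopes}

We end with the example announced in the introduction.

\begin{example}\label{disc}
Let $e\ge2$ and $K=\Qq_p(c)$, where $c^e=p$. Let $X$ be the closed unit disc, and let $T$ be induced by the compact endomorphism $z\mapsto cz$.

The operator $T$ sends the Kummer class of $1+\lambda z$, for $\lambda\in\mm$, to that of $1+\lambda cz$. The logarithmic derivative of the $p$-th power of a unit has norm at most $|p|$. So the images for $\lambda$ and $\lambda'$ are distinct in $H^1_{\ett}(X_C,\mu_p)$ whenever $|c(\lambda-\lambda')|>|p|$. Thus $T$ has infinite rank, and the power $T^m$ in Theorem \ref{mainA} is necessary.

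Next, $z$ and $dz$ are eigenvectors of $T$ with eigenvalue $c$, and the de Rham differential sends the first to the second. So the Hodge--de Rham spectral sequence does not degenerate in slope $1/e$.

Finally, the Kummer classes of the units $\exp(\lambda z)$ define a $\Zz_p$-linear map $p^2\Oo_C\to H^1_{\ett}(X_C,\Qq_p(1))$. It is injective: for $\lambda\ne0$ and $n\gg0$, the series $\exp(p^{-n}\lambda z)$ does not converge on $X_C$. The operator $T^e$ acts on its image by $p$. Hence the part of slope $1/e$ in $H^1_{\ett}(X_C,\Qq_p)$ is infinite-dimensional.
\end{example}

\end{document}
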